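# Wild attractors for asymmetric unimodal maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct wild Cantor attractors for unimodal maps with negative Schwarzian derivative and an asymmetric critical point of one-sided orders $\alpha,\beta$, whenever $1/\alpha+1/\beta\le1$. In particular, Milnor's problem has a negative answer for $C^{1,1}$ maps made of two parabolas.

## 1. Introduction

**1.1. Statement of results.** The *basin* of a closed invariant set $A$ consists of the points whose $\omega$-limit set lies in $A$. The set $A$ is a *metric attractor* if its basin has positive Lebesgue measure and no smaller closed invariant set has this property. Replacing "has positive measure" by "is not meager" defines a *topological attractor*. Milnor's problem [14] asks whether the two notions agree. A Cantor set which is a metric attractor but not a topological one is called *wild*.

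For smooth unimodal maps the answer depends on the order of the critical point. Wild attractors do not occur in order 2, by Lyubich [11] for maps with negative Schwarzian derivative and by Graczyk, Sands and Świątek [6] for all $C^3$ maps. Shen [16] extended this to orders at most 2, and Li and Shen [10] to orders slightly above 2. Bruin, Keller, Nowicki and van Strien [3] found wild attractors for Fibonacci maps of very large order; see [2], [1], [8] for other combinatorics and [4] for maps with infinitely many linear pieces. Dudko and Gaidashev [5] reached order $5.1$ with computer assistance.

The proofs of absence all assume that the map looks the same on both sides of its critical point. Kozlovski and van Strien [9] began the study of maps with different one-sided orders $\alpha<\beta$. They found super-exponential scaling for period doubling, and were led to the expectation that wild attractors never occur when $1<\alpha<\beta$. Olivares-Vinales and Shen [15] then proved that asymmetric unimodal maps have no wandering intervals.

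We show that asymmetry in fact produces wild attractors, and does so already in order 2.

*Asymmetric critical points.* For $\alpha,\beta>1$ and $K,s>0$ consider
$$
f_s(x)=\begin{cases}x^\beta-s,& x\ge0,\\ (K|x|)^\alpha-s,& x\le0.\end{cases}\tag{1}
$$
Put $\|x\|=x$ for $x\ge0$ and $\|x\|=(K|x|)^{\alpha/\beta}$ for $x\le 0$, so that $f_s(x)=\|x\|^\beta-s$. Let $p$ be the positive fixed point. If $\|-s\|\le p$, then $f_s$ is a $C^1$ unimodal map of $I=\{\|x\|\le p\}$ with negative Schwarzian derivative.

**Theorem 1.** *Let $1/\alpha+1/\beta\le1$. Suppose either that $\alpha\ne\beta$ and $K>0$ is arbitrary, or that $\alpha=\beta$ and $K$ is sufficiently large. Then there is $s$ such that $f_s$ maps $I$ into itself and*

1. *$\omega(0)$ is a Cantor set, and $\omega(x)=\omega(0)$ for Lebesgue almost every $x\in I$;*
2. *for a residual set of $x\in I$, the set $\omega(x)$ is one and the same transitive cycle of intervals.*

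*In particular, $\omega(0)$ is a wild attractor.*

The hypothesis holds for all $\alpha,\beta\ge2$. So the expectation of [9] fails for every such pair of unequal orders.

**Corollary 1.** *For every sufficiently large $K$ there is $s$ such that the map equal to $x^2-s$ for $x\ge0$ and to $K^2x^2-s$ for $x\le0$ has a wild attractor.*

This map has Lipschitz derivative and negative Schwarzian derivative, and its critical point is quadratic on each side. Hence the classification of metric attractors in [6] is false in the class $C^{1,1}$. The pairs with $1/\alpha+1/\beta>1$ are not treated here.

*The mechanism.* We follow a sequence of iterates $G_n(x)\approx A_n\|x\|^\beta-s_n$. The value $-s_n$ is so close to $0$ that a symmetric map would have an attracting cycle. However, it lies on the steep side, so $\|-s_n\|$ is large and the critical orbit is thrown back to an earlier scale. We bring it down again in such a way that all but a very thin layer of the points near $0$ come down with it. The main work is to choose the returns so that this configuration reproduces itself.

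The concluding random walk argument is the one introduced in [3], applied to an induced map on closest precritical points as in [2]. There the drift comes from a large order, and here it comes from the asymmetry. Selecting the parameter by nested intervals goes back to Jakobson [7].

*Known facts.* We use the following results.

**Fact 1** ([15]; for $\alpha=\beta$ see also [13, Ch. IV]). *The maps* (1) *have no wandering intervals.*

**Fact 2** (Singer and Mañé; see [13, Ch. II, III] and [12]). *Let $f$ be a $C^1$ unimodal map with negative Schwarzian derivative off the critical point and a repelling fixed point on the boundary. If the critical point is recurrent and nonperiodic, then all periodic orbits are hyperbolic repelling. Moreover, the points whose orbits avoid a given neighborhood of the critical point form a nowhere dense set of measure zero.*

**1.2. Normalized families.** Until the proof of Theorem 1 at the very end, we assume $\alpha\le\beta$ and write
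$$a=1/\alpha,\qquad b=1/\beta,\qquad \gamma=\beta/\alpha=a/b .$$
Thus $b\le a$, $a+b\le1$ and $\beta\ge2$.

**Definition 1.** A family $f_s(x)=h_s(\|x\|^\beta)$, $0\le s\le1/10$, is *normalized* if $h_s(u)$ is smooth in $s$ and in $u\in[-1,2]$, has nonpositive Schwarzian derivative in $u$, and satisfies
$$h_s(0)=-s,\qquad |h_s'-1|\le 1/10,\qquad|\partial_s\log h_s'|\le1 .$$

Such a map has a unique positive fixed point $p$, which is repelling. We define $I$ as before.

**Theorem 2.** *If $K$ is sufficiently large, every normalized family contains a map $f=f_s$ of $I$ into itself with recurrent nonperiodic critical point and the following property. If $f$ has no wandering intervals, then $\omega(0)$ is a Cantor set, $\omega(x)=\omega(0)$ for almost every $x\in I$, and $\omega(x)=[-s,f(-s)]$ for a residual set of $x\in I$.*

A dot denotes $\partial/\partial s$. The symbols $o(1)$, $\sim$, $O(1)$ and $\asymp$ refer to $K\to\infty$. They are uniform in all indices, and the constants ultimately depend only on $\alpha,\beta$. We put $\theta=1/\log K$.

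The *depth* of $y>0$ is $\log(1/y)$. If $\|-y\|$ has depth $E$, then $y$ has depth
$$\Sigma(E)=\log K+\gamma E .$$
The function $\kappa(Y)=\Sigma(Y)-Y$ measures the asymmetry at depth $Y$. It is nondecreasing, and $\kappa(\Sigma(Y))=\gamma\kappa(Y)$.

## 2. Distortion estimates

The following is the classical Koebe principle.

**Lemma 2.1.** *Let $\psi$, defined on an open interval $J$, be the inverse of a diffeomorphism with nonpositive Schwarzian derivative. Then $|\psi''(y)/\psi'(y)|\le 2/\operatorname{dist}(y,\partial J)$. If $J=(0,2l)$, then $|\psi'(y_2)|\le4|\psi'(y_1)|$ for $0<y_1<y_2<l$.*

*Proof.* The function $|\psi'|^{-1/2}$ is positive and concave. ∎

We shall construct iterates $G_n(x)=H_n(\|x\|^\beta)$ of $f_s$. Each is defined near $0$, for $s$ in a compact interval $\Pi_n\subset\Pi_{n-1}$, and comes with a number $r_n=r_n(s)>0$. We write
$$s_n=-G_n(0),\qquad e_n=\|-s_n\|,\qquad A_n=H_n'(0),\qquad\lambda_n=\dot s_n/s_n,$$
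and let $z_n$ be the zero of $G_n$ on the positive side. The *linear range* of $G_n$ is the set of $x$ near $0$ with $|G_n(x)|\le\theta r_n$.

**Definition 2.** These data form *generation $n$* if the following hold on $\Pi_n$.

- (G1) $H_n$ is an increasing diffeomorphism with nonpositive Schwarzian derivative, and its image contains $[-r_n/2,r_n/2]$.
- (G2) $\dot s_n\neq0$, and $s_n/r_n$ runs monotonically through $[0,\theta]$.
- (G3) $|\partial_s\log H_n'|\le C_0|\dot s_n|/r_n$ in the linear range.
- (G4) $|\lambda_0|\le\dots\le|\lambda_n|$. The logarithms of $r_n$, of $A_j$ for $j\le n$, and of $s_j,z_j$ for $j<n$ have oscillation $O(1)$.

The constant $C_0\geq1$ is fixed in Section 3. Generation $0$ is $G_0=f_s$, with $r_0=1$ and $\Pi_0=[0,\theta]$.

**Lemma 2.2.** *For $x>0$ in the linear range,*
$$G_n(x)+s_n\sim A_nx^\beta,\qquad xG_n'(x)\sim\beta\,(G_n(x)+s_n),\qquad \dot G_n(x)\sim-\dot s_n .$$
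*In particular $z_n^\beta\sim s_n/A_n$ and $\dot z_n/z_n\sim b\lambda_n$.*

*Proof.* By (G1) and Lemma 2.1, $|H_n''|/(H_n')^2=O(1/r_n)$ in the linear range. Hence $H_n'\sim A_n$ there. By (G3),
$$|\dot H_n(u)-\dot H_n(0)|\le C_0|\dot s_n|\,(H_n(u)-H_n(0))/r_n\le2C_0\theta|\dot s_n| . \qquad ∎$$

Let $S_n,E_n,Z_n,F_n$ be the depths of $s_n,e_n,z_n,r_n$. Put $T_0=0$, $T_{n+1}=Z_n$, and
$$\kappa_n=\kappa(T_n),\qquad\varphi_n=F_n-T_n,\qquad L_n(Y)=b\,(Y+\log A_n).$$
By Lemma 2.2, $Z_n=L_n(S_n)+o(1)$. Likewise, if $s_n\le y\le\theta r_n$ and $y$ has depth $Y$, then the positive preimage $G_n^{-1}(y)$ has depth $L_n(Y)+O(1)$.

## 3. The inductive step

Suppose that generations $0,\dots,n$ are given. A *route* is a sequence $(m_1,\dots,m_k)$ of indices in $\{0,\dots,n\}$. We want to choose $s$ so that $G_{m_k}\circ\dots\circ G_{m_1}$ takes $-s_n$ close to $z_n$.

The predicted depth of $e_n$ is therefore the fixed point $E$ of the affine map
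$$L_{m_1}\circ\dots\circ L_{m_k}\circ L_n\circ\Sigma,$$
whose slope is $ab^k<1$. Put
$$S=\Sigma(E),\qquad W_k=L_n(S),\qquad W_{i-1}=L_{m_i}(W_i).$$

**Definition 3.** The route is *$\varepsilon$-admissible* if, with $S_n$ read as $S$,

- (A1) $S\ge F_n+\varepsilon\kappa_n$;
- (A2) $F_{m_i}+\varepsilon\kappa_n\le W_i\le S_{m_i}-\varepsilon\kappa_n$ for $1\le i\le k$;
- (A3) $L_{m_{i+1}}\circ\dots\circ L_{m_k}(S_{m_k})\le S_{m_i}-\varepsilon\kappa_n$ for $1\le i<k$.

By (G4), all these quantities vary by $O(1)$ over $\Pi_n$. It does not matter at which parameter they are evaluated.

**Proposition 1.** *Fix $\varepsilon>0$ and a bound on $k$, and let $K$ be large. Every $\varepsilon$-admissible route gives a generation $n+1$ with*
$$G_{n+1}=P_{n+1}\circ P_{n+1},\qquad P_{n+1}=G_{m_k}\circ\dots\circ G_{m_1}\circ G_n,\qquad r_{n+1}=s_{m_k}.$$
*On $\Pi_{n+1}$ we have $E_n=E+O(1)$ and*
$$L_{n+1}(F_{n+1})=T_{n+1}+X_{n+1}+O(1),\qquad\text{where } X_{n+1}:=ab^k\varphi_{n+1}.\tag{2}$$
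*Moreover, $P_{n+1}$ decreases from a value $t_{n+1}$ to $0$ on an interval $[0,\zeta_{n+1}]$, with $\zeta_{n+1}\le t_{n+1}\le z_n$ and $\zeta_{n+1}\sim z_n$.*

*Proof.* Let $C$ be a large constant. By (A1), (G2) and (G4), there is a subinterval $\Pi\subset\Pi_n$ on which $E_n$ runs through $[E-C,E+C]$. We work on $\Pi$ and write
$$r=s_{m_k},\qquad\Theta=G_{m_k}\circ\dots\circ G_{m_1},\qquad P=\Theta\circ G_n,\qquad t=\Theta(e_n).$$

*The shape of $P$.* Let $\eta_1<\eta_0$ be the points at which the input of the last factor of $\Theta$ equals $0$ and $z_{m_k}$, respectively. By (A2), every factor is used in its linear range on $[\eta_1,2e_n]$. There $\Theta$ is increasing, with $\Theta(\eta_1)=-r$ and $\Theta(\eta_0)=0$.

By (A3), for $\eta\ge\eta_0/2$ the output of the $i$-th factor, $i<k$, is much larger than $s_{m_i}$. Lemma 2.2 and (G4) give, for $\eta_0/2\le\eta\le2e_n$,
$$\Theta+r\sim r(\eta/\eta_0)^{\beta^k},\qquad\eta\Theta'\sim\beta^k(\Theta+r),\qquad|\dot\Theta|\le\big(2r+o(1)(\Theta+r)\big)|\lambda_n|.\tag{3}$$
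Put $\nu=\beta^k/\gamma$ and $\rho=(\eta_0/e_n)^\gamma$. By (3) and (A2),
$$\rho\sim(r/t)^{1/\nu}=o(1).$$
The map $P$ decreases from $t$ to $-r$ on an interval $[0,\xi]$ with $\xi\le z_n$. Its zero $\zeta$ satisfies $G_n(\zeta)=-\rho s_n$, so $1-\zeta/z_n\asymp\rho$.

Since $\log\|y\|=\gamma^{-1}\log|y|+\text{const}$ for $y<0$, wherever (3) applies we have
$$P'\sim\nu(P+r)\frac{G_n'}{G_n},\qquad\dot P=\dot\Theta+(1+o(1))\,\nu(P+r)\frac{\dot G_n}{G_n}.\tag{4}$$

*The parameter interval.* On $\Pi$,
$$\log(z_n/t)=(\beta^k-a)(E_n-E)+O(1).$$
If $C$ is large, then $t<\zeta$ at one end of $\Pi$ and $t>\xi$ at the other. As $t$ passes from $\zeta$ to $\xi$, the ratio $-P(t)/r$ passes from $0$ to $1$. Choose a subinterval $\Pi_{n+1}$ on which $\zeta\le t\le\xi$ and this ratio stays in $[0,\theta]$, taking the values $0$ and $\theta$ at the endpoints. Then $s_{n+1}=-P(t)$ and $t\sim z_n$.

We have $H_{n+1}=P\circ\Theta\circ H_n$. The image of $H_n$ contains $(-2^\gamma s_n,0)$, and $\Theta(2e_n)>\xi$. So $\Theta\circ H_n$ maps an interval diffeomorphically onto $(0,\xi)$, and $P$ maps $(0,\xi)$ onto $(-r,t)$. This proves (G1).

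*Derivatives.* Let $x\ge0$ be in the linear range of $G_{n+1}$, and put $x'=P(x)$. Then $P(x')=o(r)$. Hence $G_n(x')\sim-\rho s_n$ and $x'\sim z_n\sim t$, and therefore $G_n(x)\sim-s_n$. From (3), (4) and Lemma 2.2,
$$P'(x')\sim-\frac{\nu\beta r}{\rho z_n},\qquad\dot P(x')\sim\frac{\nu r\lambda_n}{\rho},\qquad\dot P(x)\sim\nu z_n\lambda_n .\tag{5}$$
Taking $x=0$, we obtain
$$\dot s_{n+1}=-\dot P(t)-P'(t)\dot P(0)\sim\nu(\nu\beta-1)\,\frac{r\lambda_n}{\rho},\qquad A_{n+1}\asymp\frac{r}{\rho z_n}\cdot\frac{tA_n}{s_n}\asymp\frac r{\rho z_n^\beta}.\tag{6}$$
There is no cancellation, because $\nu\beta>1$. The second formula is (2), since $b/\nu=ab^k$.

By (6), $|\lambda_j|\le|\lambda_n|=O(\rho)\,|\dot s_{n+1}|/r$ for all $j\le n$. In particular $\frac{d}{ds}(s_{n+1}/r)\sim\dot s_{n+1}/r\ne0$, which gives (G2). It follows that $\int_{\Pi_{n+1}}|\lambda_j|\,ds=o(1)$ for $j\le n$. Together with Lemma 2.2 and (6), this gives (G4).

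It remains to check (G3). Keep $x$ fixed, and let $y$ be the input of any factor $G_m$ of $P\circ P$ other than the first. By Lemma 2.2 and (5), the total derivative of $\log|y|$ in $s$ is $O(|\lambda_n|)$ in the first pass through $P$, and $O(|\lambda_n|/\rho)$ in the second. For every factor, (G3) gives $|\partial_s\log H_m'|\le C_0\theta|\lambda_m|\le|\lambda_n|$. Also $uH_m''/H_m'=O(1)$ in the linear range, by Lemma 2.1. The chain rule now yields
$$|\partial_s\log H_{n+1}'|=O(|\lambda_n|/\rho)=O(|\dot s_{n+1}|/r).$$
For large $K$ the implied constant does not depend on $C_0$, and we take it as $C_0$. ∎

## 4. Choice of the routes

**Proposition 2.** *There are $\varepsilon>0$ and $M$, depending only on $\alpha,\beta$, with the following property. For large $K$ one can choose at every step $n\ge0$ an $\varepsilon$-admissible route of length at most $M$, with all $m_i\ge n-M$, and with $m_1<n$ if $n\ge1$.*

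The proof is an analysis of linear relations between depths. All equalities and inequalities in this section are understood up to $O(1)$. Each is derived from a bounded number of relations, so the errors do not accumulate. Monotonicity statements, which are chained over many indices, hold at each index with a margin of order at least $\log K$.

Put $X_0=0$ and
$$\Delta_n=Z_n-T_n,\qquad l_n=S_n-F_n,\qquad D_n=S_n-Z_n .$$
By (2),
$$L_n(Y)=T_n+X_n+b(Y-F_n),\qquad\Delta_n=X_n+bl_n .\tag{7}$$
Write $\Phi_n=L_n\circ\Sigma$, an affine map of slope $a$.

For a route $(m)$ of length one, with $m<n$, the depth $Z_n$ is the fixed point of $\Phi_n\circ L_m$, and
$$E_n=Z_m-b\varphi_{n+1},\qquad F_{n+1}=S_m,\qquad X_{n+1}=ab\varphi_{n+1}.\tag{8}$$
Such a route is admissible when $l_n>0$ and $0<\varphi_{n+1}<l_m$, each with margin $\varepsilon\kappa_n$. For $m=n-1$ we have $(1-ab)\varphi_{n+1}=\mu_n$, where
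$$\mu_n:=S_{n-1}-\Phi_n(T_n)=D_{n-1}-X_n-b(\kappa_n-\varphi_n).\tag{9}$$

The proof splits into two cases.

*The case $(\alpha,\beta)\ne(2,2)$.* At step $0$ use the route $(0,\dots,0)$ of length $N$. Then $S_0=\kappa_0/(1-ab^N)$ and $W_i=b^{N-i+1}S_0$, so this route is admissible for small $\varepsilon$.

The numbers $E_0$ and $X_1$ are $O(b^N\kappa_0)$. In the next finitely many steps we neglect them and take $\kappa_0$ as the unit. The strict inequalities obtained in this way persist for large $N$. Thus $S_0=1$, $T_1=b$ and $L_0(Y)=bY$.

Put $\delta=ab/(1-ab)$. As long as the route $(0)$ is used, (7) and (8) give
$$S_n=1+aZ_n,\qquad Z_1=\frac b{1-ab},\qquad\Delta_n=\delta\ \ (n\ge2),\qquad l_n=\delta\,(1+a(n-1)).$$
In particular
$$(1-ab)\varphi_3=1-b-2ab=(1-a-b)+a(1-2b)>0 .$$
Let $n_0\ge3$ be the last index for which these formulas give $\varphi_{n_0}>0$. Then $\varphi_{n_0}\le\delta$.

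Use the route $(0)$ at steps $1,\dots,n_0-1$ and the route $(n_0-1)$ at step $n_0$. By (9), $\varphi_{n_0+1}=\varphi_{n_0}$, which lies in $(0,l_{n_0-1})$. Also $l_{n_0}=\gamma T_{n_0}-a\varphi_{n_0}>0$. So all these routes are admissible. Now fix a large $N$.

All later routes will have length one as well. We denote the route at step $i\geq1$ by $(m(i))$. The sequence $m(i)$ will be nondecreasing, so it never takes the value $1$.

**Lemma 4.1.** *For the steps $i\ge1$ already made:*

1. *$D_i\ge ab\,\kappa_{i+1}$;*
2. *$L_{i+1}-L_i=X_{i+1}+b(S_i-F_{i+1})\ge ab\,D_i$;*
3. *if $i\ge2$, then $\Delta_i\ge a^2b^2\kappa_i$ and $S_i\ge S_{i-1}+a\Delta_i$.*

*Proof.* Let $m=m(i)$. We first observe that
$$\gamma(Z_m-E_m)\ge ab\,\gamma(S_m-E_m)=ab\,\kappa(S_m).\tag{10}$$
For $m\ge2$, this follows from $E_m\le T_m$ and $\Delta_m=ab\varphi_m+bl_m\ge ab(S_m-T_m)$. For $m=0$, it holds because $Z_0=bS_0$ and $E_0$ is negligible.

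By (8), $D_i=\gamma(Z_m-E_m)+(1-a)\varphi_{i+1}$. Since $S_m>T_{i+1}$, (10) gives assertion 1.

The other two assertions are proved together by induction, starting from $S_1>S_0$ and $L_1-L_0=X_1>0$. The identity in assertion 2 comes from evaluating both functions at $F_{i+1}$. The inequality follows because $D_i=(S_i-F_{i+1})+\varphi_{i+1}$ and $F_{i+1}=S_{m(i)}\le S_i$. Next,
$$E_i=L_{m(i)}(Z_i)\ge L_{m(i-1)}(Z_i)=E_{i-1}+b\Delta_i ,$$
so $S_i\ge S_{i-1}+a\Delta_i$. Finally, $\Delta_i\ge ab\varphi_i+b(S_{i-1}-F_i)\ge abD_{i-1}$. ∎

Now let $n>n_0$ and $j=m(n-1)$. For $j\le m<n$, let $Y_m$ be the fixed point of $\Phi_n\circ L_m$. These points increase with $m$. The rule is:

> $m(n)$ is the largest $m\in[j,n-1]$ such that $Y_m\ge F_m+\varepsilon\kappa_n$.

For $m\ge j$ we have $T_n<S_j\le\Sigma(T_m)$. Hence
$$\kappa_n\le\gamma\kappa_m,\qquad T_n-T_m\le\kappa_m .\tag{11}$$
By Lemma 4.1(3), the second inequality bounds $n-m$ in terms of $\alpha,\beta$.

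Since $L_j(T_n)=E_{n-1}$,
$$Y_j-T_n\ge\Phi_n(E_{n-1})-T_n=X_n+b(S_{n-1}-F_n)\ge abD_{n-1}\ge a^2b^2\kappa_n .$$
As $T_n>F_j$, the index $j$ satisfies the condition in the rule when $\varepsilon$ is small. So $m=m(n)$ is defined, and the lower bound in (A2) holds. The predicted depth $S$ is at least $S_{n-1}+a(Y_m-T_n)\ge F_n+a^3b^2\kappa_n$, which is (A1).

It remains to prove the upper bound in (A2), namely $S_m-Y_m\ge\varepsilon\kappa_n$.

Suppose first that $m<n-1$. Then $Y_{m+1}<F_{m+1}+\varepsilon\kappa_n$, while $Y_{m+1}-Y_m\ge a(L_{m+1}-L_m)\ge aX_{m+1}$. Thus
$$S_m-Y_m\ge(S_m-F_{m+1})+a^2b\varphi_{m+1}-\varepsilon\kappa_n .\tag{12}$$
The right side is at least $a^2bD_m-\varepsilon\kappa_n\ge(a^3b^2/\gamma-\varepsilon)\kappa_n$. This suffices for small $\varepsilon$.

Suppose now that $m=n-1$. We need a lower bound on $\mu_n$. Substitute $T_n=S_j-\varphi_n$, $F_n=S_j$ and $S_{n-1}=\Sigma(Z_j-b\varphi_n)$ in (9). This gives
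$$\mu_n=(1-ab)\varphi_n+Q,\qquad Q=\gamma(Z_j-E_j)-a(S_j-E_j).\tag{13}$$
There are two possibilities.

(i) $j<n-2$. Then step $n-1$ was made by the rule, and (12) applies to it:
$$\varphi_n\ge S_j-F_{j+1}-\varepsilon\kappa_n\ge S_j-S_{j-1}-\varepsilon\kappa_n\ge a\Delta_j-\varepsilon\kappa_n .$$
By (7), $Q=\gamma(1-b)(T_j-E_j)-a(1-a)\varphi_j$. By (8), $T_j-E_j\ge b\varphi_{j+1}\ge b(\varphi_j-\Delta_j)$. Therefore
$$\mu_n\ge ab(1-a)\Delta_j+a(a-b)\varphi_j-\varepsilon\kappa_n\ge\big(a^3b^3(1-a)/\gamma-\varepsilon\big)\kappa_n .$$

(ii) $j=n-2$. Then $\gamma(Z_j-E_j)=\kappa_{n-1}-D_j$, so
$$Q=(1-b)(\kappa_{n-1}-D_j)-aD_j .$$
By (9) at step $n-1$, $(1-ab)\varphi_n\ge D_j-b\kappa_{n-1}$. Using (13) and then (10), we get
$$\mu_n\ge(1-a-b)\kappa_{n-1}+(a-b)(\kappa_{n-1}-D_j)\ge\big(1-a-b+ab(a-b)\big)\kappa_{n-1}.$$
The last coefficient is positive, because $a+b\le1$, $b\le a$ and $(a,b)\ne(\tfrac12,\tfrac12)$.

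In view of (11), both cases give $\mu_n\ge\varepsilon\kappa_n$ for small $\varepsilon$. This completes the induction.

*The quadratic case.* Let $\alpha=\beta=2$. Then $\kappa_n=\log K$, which we take as the unit. The coefficient in (ii) vanishes, and we need routes of length two. We use

- the route $(0,0)$ at step $0$;
- the route $(0)$ at steps $1$ and $2$;
- for $n\ge3$, the route $(n-1,n)$ if $3$ divides $n$, and the route $(n-1)$ otherwise.

For the route $(n-1)$, relations (8) and (9) read
$$\varphi_{n+1}=\tfrac43\big(D_{n-1}-X_n-\tfrac12(1-\varphi_n)\big),\qquad D_n=1-D_{n-1}+\tfrac12\varphi_{n+1}.\tag{14}$$

For the route $(n-1,n)$, assume $X_n=\varphi_n/4$ and put $d=T_n-E_n$. By (7), $\Delta_n=\frac12-\frac14\varphi_n-\frac12d$. We also have
$$\varphi_{n+1}=D_n=1-d-\Delta_n,\qquad W_1=Z_n-\tfrac12\varphi_{n+1},\qquad 2d=S_{n-1}-W_1 .$$
Solving these equations gives
$$d=\tfrac47\big(D_{n-1}-\tfrac14+\tfrac38\varphi_n\big),\qquad\varphi_{n+1}=\tfrac17(4-2D_{n-1}+\varphi_n),\qquad X_{n+1}=\tfrac18\varphi_{n+1}.\tag{15}$$
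This route is admissible if
$$0<2d<l_{n-1},\qquad\varphi_n<\Delta_n<D_{n-1},\qquad\varphi_{n+1}>0 .\tag{16}$$
These conditions also imply $l_n=\varphi_{n+1}+\Delta_n-\varphi_n>\varphi_{n+1}$.

The first three steps give the following values, and are admissible.

| $n$ | $l_n$ | $D_n$ | $\varphi_{n+1}$ | $X_{n+1}$ |
|---|---|---|---|---|
| 0 | $8/7$ | $4/7$ | $4/7$ | $1/14$ |
| 1 | $5/21$ | $13/21$ | $8/21$ | $2/21$ |
| 2 | $8/21$ | $10/21$ | $2/21$ | $1/42$ |

At step $3$ we find $d=22/147$ and $\Delta_3=59/147$. So (16) holds, and $\varphi_4=22/49$.

Suppose now that an admissible step $n$, with $3\mid n$, has produced $\tau:=\varphi_{n+1}=D_n\in[0.44,0.47]$. By (14), step $n+1$ gives
$$\varphi_{n+2}=\frac{11\tau-4}6\in(0,l_n),\qquad D_{n+1}=\frac23-\frac\tau{12},\qquad l_{n+1}=\frac43-\frac{23\tau}{12}>0.43 .$$
Step $n+2$ gives
$$\varphi_{n+3}=\frac\tau2\in(0,l_{n+1}),\qquad D_{n+2}=\frac{1+\tau}3,\qquad l_{n+2}=l_{n+1}+\frac13-\frac\tau6>0.68 .$$
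At step $n+3$, formula (15) gives $d=(4+25\tau)/84\in(0.17,0.19)$ and $\Delta_{n+3}\in(0.34,0.36)$, so (16) holds. Finally,
$$\varphi_{n+4}=\frac{20-\tau}{42}\in[0.46,0.466].$$
This lies in the interior of $[0.44,0.47]$, so the errors are absorbed and the cycle repeats with uniform margins. Proposition 2 is proved. ∎

## 5. Attractors

*Proof of Theorem 2.* Apply Propositions 1 and 2, and take $f=f_s$ with $s\in\bigcap\Pi_n$. The interval $I$ is invariant because $e_0$ is small. By (7) and (A1), $z_{n+1}/z_n=o(1)$. The points $G_n(0)=-s_n$ are nonzero and tend to $0$. So the critical point is recurrent and nonperiodic, and all periodic orbits are repelling by Fact 2. From now on assume that $f$ has no wandering intervals.

*The topological attractor.* Let $J_*=[-s,f(-s)]$. This interval is invariant, and every interior point of $I$ eventually enters it. Let $C_n^\pm$ be the positive and negative components of $\{0<\|x\|<z_n\}$.

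There are no wandering intervals and no nonrepelling cycles. Hence every nondegenerate interval has an iterate which contains a neighborhood of $0$, and therefore some $C_n^+$. Now
$$G_n(C_n^\pm)=(-s_n,0)\supset C_{m_1}^-,$$
where $m_1$ is the first index of the route at step $n$, and $m_1<n$ for $n\ge1$. Continuing, we cover $C_0^-$ or $C_0^+$, then $(-s,0)$, and then the interior of $J_*$.

So $f$ is transitive on $J_*$, and $\omega(x)=J_*$ for a residual set of points. By compactness we also obtain:

$(*)$ For each $\delta>0$ there is $\delta'>0$ such that all iterates of an interval of length at least $\delta$ have length at least $\delta'$.

*The Cantor set.* For $n\ge1$ write $G_n=f^{q_n}$, and put
$$\Omega_n=\bigcup_{0\le i\le q_n}f^i\big(\{\|x\|\le\zeta_n\}\big),\qquad\Omega_n^*=\bigcup_{m\ge n}\Omega_m .$$
The factorization of $G_{n+1}$ shows that $\Omega_{n+1}\subset\Omega_{n-M}\cup\dots\cup\Omega_n$ for $n>M$. Hence $\Omega_n^*=\Omega_n\cup\dots\cup\Omega_{n+M}$. This set is compact and contains the critical orbit.

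Each interval in $\Omega_n$ contains a point of the critical orbit and has $[-s_n,t_n]$ as an iterate. By $(*)$, the lengths of these intervals tend to $0$ as $n\to\infty$. Therefore
$$\bigcap_n\Omega_n^*=\omega(0).\tag{17}$$

The fixed point of $f$ in $(-s,0)$ does not lie in $[-s_m,t_m]$ for large $m$. So it does not lie in $\Omega_m$, and hence not in $\omega(0)$. It follows that $\omega(0)$ contains no interval, since otherwise it would contain $J_*$. It is perfect because $0$ is recurrent and nonperiodic. Thus it is a Cantor set.

*The random walk.* Let $2C_n^\pm$ be the image of $C_n^\pm$ under $x\mapsto2x$. An *$n$-branch* is an interval together with an iterate of $f$ which maps it onto $C_n^\pm$ and extends to a diffeomorphism onto $2C_n^\pm$. The identity is allowed as an iterate. Up to a countable set, $I$ is a disjoint union of $0$-branches, because $f(x)<x$ on $(0,p)$.

Let $(m_1,\dots,m_k)$ be the route at step $n$. Up to a countable set, we divide $C_n^\pm$ into branches whose extensions are defined inside $C_n^\pm$.

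1. The part $\|x\|<z_{n+1}$ is an $(n+1)$-branch, with the identity map.

2. The part $z_{n+1}<\|x\|<\zeta_{n+1}$ is mapped by $P_{n+1}$ diffeomorphically onto $(0,\zeta_{n+1})$. Iterate $P_{n+1}$ until the point falls in $C_{n+1}^+$. Only countably many points never do so, since $P_{n+1}$ is monotone and all cycles are repelling. As $\zeta_{n+1}\geq2z_{n+1}$, this part is a union of $(n+1)$-branches.

3. The *shell* $\zeta_{n+1}<\|x\|<z_n$ consists of $k$ intervals. The first is mapped by $G_n$ onto $C_{m_1}^-$. For $i\geq2$, the $i$-th is mapped by $G_{m_{i-1}}\circ\dots\circ G_{m_1}\circ G_n$ onto $C_{m_i}^+$. Each of these maps extends up to its value at $0$. By (A2), that value has norm much larger than $z_{m_i}$. So the $i$-th interval is an $m_i$-branch.

Pulling back, we divide every $n$-branch into smaller branches. Repeating this assigns to almost every $x\in I$ a sequence of indices $n_0(x)=0,\,n_1(x),\,n_2(x),\dots$.

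The shell lies at the outer end of $C_n^\pm$ and has relative length $o(1)$, since $\zeta_{n+1}\sim z_n$. By the second assertion of Lemma 2.1, its preimage occupies a fraction $o(1)$ of any $n$-branch. Thus, conditionally on the past, the index increases by $1$ with probability $1-o(1)$. Otherwise it decreases by at most $M$.

For large $K$ the conditional mean of the increment is at least $1/2$. By the strong law of large numbers for bounded martingale differences, $n_i(x)\to\infty$ for almost every $x$.

For such a point $x$ we have $0\in\omega(x)$, and so $\omega(0)\subset\omega(x)$. During a step which starts with index $n>M$, the orbit stays in $\Omega^*_{n-M}$. Hence $\omega(x)\subset\omega(0)$ by (17). ∎

*Proof of Theorem 1.* If $\alpha=\beta$, the family (1) is normalized, with $h_s(u)=u-s$. Theorem 2 and Fact 1 give the result. This also proves Corollary 1.

Now let $\alpha\ne\beta$, in either order, and fix $K>0$. We shall find a return map which, after rescaling, forms a normalized family with an arbitrarily large constant in place of $K$. We have
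$$\frac{d}{ds}\log\frac{\|-s\|}{p}=\frac{\alpha}{\beta s}-\frac1{\beta s+(\beta-1)p}>0 .$$
The ratio $\|-s\|/p$ tends to $0$ as $s\to0$ and to $\infty$ as $s\to\infty$. So there is a parameter $s_\infty$ at which $f_s^2(0)$ crosses $p$ transversally, and $I$ is invariant for $s\le s_\infty$.

Let $\Lambda_s>1$ be the multiplier of $p$. Let $\chi_s$ be the Koenigs coordinate at $p$, extended to $(-s,\infty)$ by the right inverse branch of $f_s$. It is analytic in both variables. If $\alpha>\beta$, put $y_s=0$ and $i=0$. If $\alpha<\beta$, let $y_s$ be the negative zero of $f_s$ and put $i=1$. In both cases $y_s\in(-s,p)$ for $s$ near $s_\infty$. Define
$$H_s(u)=f_s^i\circ\chi_s^{-1}\big(\Lambda_s^j\,\chi_s(f_s(u-s))\big).$$
Then $f_s^{j+2+i}(x)=H_s(\|x\|^\beta)$ wherever this is defined.

The function $\chi_s(f_s(u-s))$ vanishes at $(s,u)=(s_\infty,0)$, and both its partial derivatives are nonzero there. Write $\Lambda=\Lambda_{s_\infty}$. For large $j$ there is a parameter $\hat s<s_\infty$, with $s_\infty-\hat s\asymp\Lambda^{-j}$, at which $f_s^{j+2}(0)=y_s$. There $H_{\hat s}(0)=0$. In this part of the proof, asymptotic notation refers to $j\to\infty$.

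For $|u|,|s-\hat s|=o(\Lambda^{-j})$ we have
$$|H_s'|\asymp|\dot H_s|\asymp\Lambda^j,\qquad|\partial_u\log|H_s'||+|\partial_s\log|H_s'||=O(\Lambda^j).\tag{18}$$
The map $H_s$ has nonpositive Schwarzian derivative. It is increasing if $\alpha<\beta$ and decreasing if $\alpha>\beta$.

Let $\ell=\max(\alpha,\beta)$ and $\ell'=\min(\alpha,\beta)$. Substitute $x=\sigma\tilde x$, with $\sigma>0$ if $\alpha<\beta$ and $\sigma<0$ otherwise. The side of order $\ell$ becomes the positive one. The return map takes the form $h(\|\tilde x\|^\ell)$, where the new norm has exponents $\ell',\ell$ and constant
$$\tilde K\asymp|\sigma|^{1-\ell/\ell'}.$$
Here $h(\tilde u)=\sigma^{-1}H_s(c|\sigma|^\ell\tilde u)$ is increasing, and $c>0$ is a constant.

Choose $|\sigma|\asymp\Lambda^{-j/(\ell-1)}$ so that $h'(0)=1$ at $\hat s$. Then $\sigma\to0$ and $\tilde K\to\infty$. Take $\tilde s=-h(0)$ as the new parameter. The ranges $\tilde s\in[0,1/10]$ and $\tilde u\in[-1,2]$ correspond to $|s-\hat s|,|u|=O(|\sigma|\Lambda^{-j})$. In particular $s<s_\infty$ throughout. By (18),
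$$h'=1+O(|\sigma|),\qquad\partial_{\tilde s}\log h'=O(|\sigma|).$$
So the family is normalized for large $j$. Its maps have no wandering intervals, by Fact 1.

Theorem 2 now provides a parameter for which the return map, on an invariant interval around $0$, has a Cantor metric attractor and an interval as its topological attractor. By Fact 2, the points of $I$ which enter the interior of this invariant interval form an open dense set of full measure. The $f_s$-orbits of the two attractors are the Cantor set and the cycle of intervals required in Theorem 1. ∎
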